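\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sym}{\operatorname{sym}^2}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Symmetric square $L$-functions without real zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for a positive proportion of the Hecke eigenforms $f$ for $SL_2(\mathbb Z)$ of weight between $K$ and $2K$, the symmetric square $L$-function $L(s,\sym f)$ is positive on the whole segment $[0,1]$. In particular, infinitely many cuspidal $L$-functions of degree three have no non-trivial real zero. The proof is unconditional and does not count zeros. Near the central point we control the signs of Taylor coefficients by means of a quadratic form, and away from it we compare the logarithmic derivative with a sum of independent random variables.
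\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our aim in this paper is to exhibit many $L$-functions of degree three with no real zero in the critical strip. The Generalized Riemann Hypothesis allows such a zero only at $s=1/2$. For a given $L$-function this prediction can usually be checked by computer, but it is much harder to establish it for infinitely many members of a family.

Conrey and Soundararajan \cite{CS} did so in degree one: they proved that $L(s,\chi_{-8d})$ has no zero in $[0,1]$ for at least $20\%$ of the odd square-free $d$. For cusp forms of large weight, results of the same kind are due to them (unpublished) and to Goldfeld and Huang \cite{GH}. In degree four, Ricotta \cite{Ri} found a positive proportion of Rankin--Selberg $L$-functions with at most eight zeros in $[0,1]$. These works bound the average number of zeros in a box, using a lemma of Selberg and a mollified second moment. Whether the bound is small enough to exclude zeros depends on the length of the mollifier.

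\subsection{The symmetric square family}
Let $H_k$ be the set of normalized cuspidal Hecke eigenforms of weight $k$ for $SL_2(\mathbb Z)$, and let $\HH(K)$ be the union of the $H_k$ over even $k\in[K,2K]$, so that $|\HH(K)|\asymp K^2$. If $f\in H_k$ has Fourier coefficients $\lambda_f(n)n^{(k-1)/2}$, then
\[
L(s,\sym f)=\zeta(2s)\sum_{n\ge1}\frac{\lambda_f(n^2)}{n^s}\qquad(\Re s>1).
\]
Put $\gamma_k(s)=\pi^{-3s/2}2^{-s}\Gamma(\frac{s+1}2)\Gamma(s+k-1)$. By the work of Shimura \cite{Sh} and of Gelbart and Jacquet \cite{GJ}, $L(s,\sym f)$ is a cuspidal $L$-function on $GL_3$, and $\gamma_k(s)L(s,\sym f)$ is entire, decays rapidly in vertical strips and is invariant under $s\mapsto1-s$.

Goldfeld, Hoffstein and Lieman \cite{HL} showed that there is no zero in $[1-c/\log k,1]$. At the other end of the segment, Khan \cite{Kh} proved that $L(1/2,\sym f)\neq0$ for a harmonically weighted proportion $19/27-o(1)$ of the family, and Balkanova and Frolenkov \cite{BF} recently raised this to $76.69\%$. Yin \cite{Yi} obtained a zero density estimate of Selberg type for $\Re s>1/2+1/\log K$. These statements leave room for every form to have a real zero at distance about $1/\log K$ from the central point. As far as we know, the following question has remained open.

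\begin{center}
\textbf{Question}: Are there infinitely many $f$ for which\\ $L(s,\sym f)$ has no zero in $[0,1]$?
\end{center}

\subsection{Positivity on the critical segment}
We answer this question with a positive proportion.

\begin{thm}\label{Main}
There is an absolute constant $c>0$ such that, for all large $K$, at least $c|\HH(K)|$ forms $f\in\HH(K)$ satisfy
\[
L(s,\sym f)>0\qquad\text{for all }0\le s\le1 .
\]
\end{thm}

Since $\zeta(s)<0$ on $[0,1)$, we deduce the following.

\begin{cor}
For a positive proportion of $f\in\HH(K)$, the Rankin--Selberg $L$-function $L(s,f\times f)=\zeta(s)L(s,\sym f)$ is negative throughout $[0,1)$.
\end{cor}

\begin{rem}\
\begin{itemize}
\item We do not compute $c$, and the value furnished by the proof is very small. The average over the weight is essential to our argument.
\item We never evaluate the off-diagonal terms of the Petersson formula, and our mollifier has length an arbitrarily small power of $K$.
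\item Yun and Zhang \cite{YZ} consider a stronger property, the non-negativity of all central derivatives of the completed $L$-function. It is established in \cite{GH} for infinitely many forms on $GL_2$. We do not prove it here.
\end{itemize}
\end{rem}

\section{Outline of the proof}

\subsection{The main ideas}
Write $s=1/2+x/\log K$ and $u_n=\log n/\log K$. Up to a positive factor and a small error, $L(s,\sym f)$ equals
\begin{equation}\label{Series}
\sum_{n\le K}\frac{\lambda_f(n^2)}{\sqrt n}\,\frac{\sinh (x(1-u_n))}{x}
=\sum_{m\text{ odd}}\frac{x^{m-1}}{m!}\sum_{n\le K}\frac{\lambda_f(n^2)}{\sqrt n}(1-u_n)^m .
\end{equation}

For $x\le14$ we use the simplest case of Descartes' rule of signs. We construct a function of the inner sums in \eqref{Series}, homogeneous of degree two, which has a positive mean and which can be positive only when the sums with $m=1,3,\dots,13$ have the same sign. The later terms are compared with the one for $m=13$.

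For $x\ge14$ we use the Euler product. The first part of the Dirichlet series, say $A(x)$, satisfies $A'+PA=E$, where $P$ is a sum over prime powers and $E$ is exponentially small in $x$. Hence $A$ keeps its sign unless $P$ is unusually large, and we control $P$ through a random model. A rule of signs and a random model for the logarithmic derivative near $1/2$ were combined by Baker and Montgomery \cite{BM}, and quantitatively by Klurman, Lamzouri and Munsch \cite{KLM}, to produce real zeros of Fekete polynomials. Here the two tools serve to exclude zeros.

To reach a positive proportion we multiply by a short mollifier, made of truncated exponentials as in Radziwi\l\l\ and Soundararajan \cite{RS} and Harper \cite{Ha}. When $n$ is close to $K$ the product is too long for our mean value estimate. For these terms we keep only the part of the mollifier that fits and bound the rest pointwise. The loss is affordable because the kernel in \eqref{Series} vanishes at $n=K$.

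\subsection{Notation and conventions}
We put $\LL=\log K$ and $u_n=(\log n)/\LL$. The letter $p$ denotes a prime, $q$ a prime power, and $\Lambda$ the von Mangoldt function. We let $J$ be a large integer, take $K$ large in terms of $J$, and set
\[
\tau=e^{-J},\qquad y_j=K^{e^{-j}},\qquad y=y_J .
\]
Implied constants are independent of $J$ and $K$ unless a subscript says otherwise. By $o(1)$ we mean a quantity $\varepsilon(J,K)$ with
\[
\lim_{J\to\infty}\limsup_{K\to\infty}|\varepsilon(J,K)|=0 .
\]
The integer $J$ is fixed at the end of the proof.

\section{Mean values of Hecke eigenvalues at squares}

Given angles $\theta_p\in[0,\pi]$, let $b(n)$ be the multiplicative function with $b(p^j)=\sin((2j+1)\theta_p)/\sin\theta_p$. By Deligne's theorem \cite{De}, each $f$ determines angles for which $b(n)=\lambda_f(n^2)$. In the \emph{random model} the $\theta_p$ are independent with density $\frac2\pi\sin^2\theta$. We write $\ex$ and $\|\cdot\|_r$ for the expectation and the $L^r$ norm in this model, in which the $b(n)$ are orthonormal.

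A \emph{polynomial of length $X$} is a linear combination of the $b(n)$ with $n\le X$. Since
\begin{equation}\label{Hecke}
b(p^i)b(p^j)=\sum_{|i-j|\le l\le i+j}b(p^l),
\end{equation}
a product of polynomials of lengths $X$ and $X'$ is a polynomial of length $XX'$.

Fix a smooth function $h\ge0$, not identically zero, supported in $[1,3/2]$. We give $f\in H_k$ a mass proportional to $h(\frac{k-1}K)\omega_f$, where
\[
\omega_f=\frac{2\pi^2}{(k-1)L(1,\sym f)} .
\]
This defines a probability measure $\mathbb P_\HH$ on $\HH(K)$, with expectation $\ex_\HH$ and $L^2$ norm $\|\cdot\|_\HH$.

\begin{lem}\label{Orth}
For every polynomial $Q$ of length $X\ge1$ we have
\[
\|Q\|_\HH^2=\big(1+O(X^5/K^5)\big)\|Q\|_2^2 .
\]
\end{lem}

\begin{proof}
Let $\mathcal J(t)=\sum_{k\text{ even}}i^kh(\frac{k-1}K)J_{k-1}(t)$. By \cite[Lemma 5.8]{Iw} and \cite[Corollary 8.2]{ILS}, in the form stated in \cite[Section 2]{Kh},
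\[
2\mathcal J(t)=-\frac K{\sqrt t}\,\Im\Big(e^{it-i\pi/4}\,\hbar\Big(\frac{K^2}{2t}\Big)\Big)+O\Big(\frac t{K^4}\Big),
\]
where $\hbar(v)=\int_0^\infty h(\sqrt u)(2\pi u)^{-1/2}e^{iuv}du\ll v^{-5/2}$. Thus $\mathcal J(t)\ll t^2/K^4$ for $t\ge1$. The same holds for $t<1$, because $|J_{k-1}(t)|\le t^{k-1}/(k-1)!$. The Petersson formula gives
\begin{multline*}
\sum_{k\text{ even}}h\Big(\frac{k-1}K\Big)\Big(\sum_{f\in H_k}\omega_f\lambda_f(m^2)\lambda_f(n^2)-\delta_{m,n}\Big)\\
=2\pi\sum_{c\ge1}\frac{S(m^2,n^2;c)}c\,\mathcal J\Big(\frac{4\pi mn}c\Big)\ll\frac{(mn)^2}{K^4},
\end{multline*}
by the trivial bound for the Kloosterman sum. Dividing by the total mass, which is the case $m=n=1$, we get $\ex_\HH\, b(m)b(n)=\delta_{m,n}+O((mn)^2/K^5)$. The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

The Euler factors of $\sum b(n)n^{-s}$ are
\[
F_p(s)=\frac{1+p^{-s}}{(1-e^{2i\theta_p}p^{-s})(1-e^{-2i\theta_p}p^{-s})}
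=\exp\Big(\sum_{j\ge1}\frac{c(p^j)}{jp^{js}}\Big),
\]
where $c(p^j)=2\cos(2j\theta_p)-(-1)^j$. Note that $c(q)$ is a polynomial of length $q$, that $|c(q)|\le3$, that $c(p)=b(p)$ and that $\ex\, c(p^2)=-1$. We shall work with the sums
\begin{gather*}
S(\varphi)=\sum_n\frac{b(n)}{\sqrt n}\varphi(u_n),\qquad
\Pi(\psi)=\frac1\LL\sum_q\frac{c(q)\Lambda(q)}{\sqrt q}\psi(u_q),\\
B(\kappa)=\frac1\LL\sum_{n,q}\frac{b(n)c(q)\Lambda(q)}{\sqrt{nq}}\kappa(u_n,u_q).
\end{gather*}
Logarithmic differentiation gives $b(n)\log n=\sum_{mq=n}b(m)c(q)\Lambda(q)$. Therefore
\begin{equation}\label{Convolution}
B\big(\varphi(u)\psi(v)\big)=S(\varphi)\Pi(\psi),\qquad B\big(\varphi(u+v)\big)=S\big(u\varphi(u)\big).
\end{equation}
A superscript $\sharp$ on $S$, $\Pi$, $B$ or a sum restricts $n$ and $q$ to integers with no prime factor $\le y$. We also put $\Pi^\flat=\Pi-\Pi^\sharp$.

\section{Mollified sums and the logarithmic derivative}

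For $j\ge J$ define
\[
Z_j=\sum_{y_{j+1}<p\le y_j}\frac{b(p)}{\sqrt p},\qquad
X_j=Z_j-\sum_{y_{j+1}<p\le y_j}\frac1{2p},\qquad
\mathfrak m_j=\sum_{0\le r\le20j}\frac{(-X_j)^r}{r!}.
\]
The product $M_j=\prod_{i\ge j}\mathfrak m_i$ has finitely many factors different from $1$. It is a polynomial of length $K^{\ell_j}$, where $\ell_j=40je^{-j}$. For real $\xi$ let
\[
G_j(\xi)=M_j\prod_{p\le y_j}F_p\Big(\frac12+\frac{i\xi}\LL\Big).
\]
We write $M=M_J$ and $G=G_J$. With $\gamma_0$ denoting Euler's constant, we set
\[
V=e^{-\gamma_0}/\tau,\qquad N=V^{1/2}\|G(0)\|_2 .
\]

Fix a smooth function $\chi_0:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and let $\chi(u)=\chi_0(J(1-u))$. For a smooth real function $\varphi$ on $[0,1]$ we define
\[
\cS(\varphi)=\frac MN\,S(\chi\varphi).
\]
The first result of this section says that $\cS$ is asymptotically an isometry. Here $r_0$ is an absolute constant, specified after Lemma \ref{Small}.

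\begin{pro}\label{Isometry}
We have $\|\cS(\varphi)\|_\HH\ll\|\varphi\|_{C^{r_0}[0,1]}$. For fixed $\varphi$,
\[
\|\cS(\varphi)\|_\HH^2=\int_0^1\varphi(u)^2du+o(1).
\]
\end{pro}

Next fix a smooth function $\eta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,0.48]$ and to $0$ on $[0.49,\infty)$. For $x\ge14$ put
\begin{gather*}
A(x)=\sqrt{28}\,\cS(e^{-xu}\eta(u)),\qquad U=A(14),\qquad P(x)=\Pi(e^{-xv}\eta(v)),\\
\mu(x)=\int_0^\infty\Big(2e^{-14v}-\frac12\Big)e^{-xv}\eta(v)\,dv .
\end{gather*}
Let $\Omega$ be the set of $f\in\HH(K)$ such that $|\sum_{J\le i<j}Z_i|\le j/10$ for all $j>J$.

\begin{pro}\label{LogDer}\
\begin{itemize}
\item[1.] Uniformly for $x\ge14$ we have $\|A'(x)+P(x)A(x)\|_\HH\le(8+o(1)x^{r_0})e^{-0.48x}$.
\item[2.] The norm $\|U\cdot(P(x)-\mu(x))\|_\HH$ is $\ll1/x$ uniformly for $x\ge14$, and is at most $0.55/x+o(1)$ for fixed $x$.
\item[3.] We have $\|U\one_{\Omega^c}\|_\HH=o(1)$ and $\ex_\HH U^4\ll_J1$.
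\end{itemize}
\end{pro}

We treat the small and the large primes separately, and then combine them.

\subsection{The small primes}
We use Hoeffding's inequality in the following form. If the $Y_p$ are independent, real and centred, with $|Y_p|\le a_p$, then $\ex\exp(t\sum Y_p)\le\exp(\frac12t^2\sum a_p^2)$ for real $t$. In particular $\|\sum Y_p\|_r\ll_r(\sum a_p^2)^{1/2}$.

\begin{lem}\label{Small}
There is an absolute integer $a\ge 1$ such that, for $j\ge J$,
\[
\|G_j(\xi)\|_8\ll(1+e^{-j}|\xi|)^a,\qquad \|G(\xi)-G(0)\|_4\ll\tau(1+|\xi|)^{a+1}.
\]
Moreover $\|G(0)\|_2\asymp1$, so that $N\asymp e^{J/2}$. If $x\ge0$ and $|\psi(v)|\le e^{-xv}$, then
\begin{equation}\label{SmallPi}
\|\Pi^\flat(\psi)\|_8\ll\min(\tau,1/x).
\end{equation}
\end{lem}

\begin{proof}
We apply Hoeffding's inequality to the primes and the trivial bound to the higher powers. This shows that the left side of \eqref{SmallPi} is
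\[
\ll\Big(\sum_{p\le y}\frac{u_p^2e^{-2xu_p}}p\Big)^{1/2}+\sum_{p\le y}\frac{u_pe^{-2xu_p}}p\ll\min(\tau,1/x).
\]

Write $G_j(\xi)=e^{T_j(\xi)}\prod_{i\ge j}\mathfrak m_ie^{X_i}$. Estimating the tail of the exponential series gives
\begin{equation}\label{TruncExp}
|\mathfrak m_ie^{X_i}-1|\le2^{-20i}e^{3|X_i|}.
\end{equation}
The $X_i$ are independent, and their exponential moments are bounded by Mertens' theorem. So the product over $i$ has $L^r$ norm $\ll_r1$, and mean at least $1/2$. With $t=\xi/\LL$, the exponent is
\[
T_j(\xi)=\sum_{p\le y_j}\Big(\frac{b(p)(p^{-it}-1)}{\sqrt p}+\frac{(c(p^2)+1)p^{-2it}}{2p}\Big)+\sum_{p\le y_j}\frac{1-p^{-2it}}{2p}+O(1).
\]
The terms of the first sum are independent and centred, and
\[
\sum_{p\le y_j}\frac{\min(1,|\xi|u_p)}p\ll\log(2+e^{-j}|\xi|).
\]
Hence $\|e^{\pm T_j(\xi)}\|_{16}\ll(1+e^{-j}|\xi|)^a$ for some $a$, and H\"older's inequality gives the bound for $G_j$. We also get $1/2\le\|G(0)\|_2\|e^{-T_J(0)}\|_2\ll\|G(0)\|_2$. Finally $G'(\xi)=-iG(\xi)\Pi^\flat(e^{-i\xi v})$, so the bound for $G(\xi)-G(0)$ follows from \eqref{SmallPi}.
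\end{proof}

From now on $r_0=a+3$.

\subsection{The large primes}
For $\sigma>0$ let
\[
F(\sigma)=S^\sharp(e^{-\sigma u})=\prod_{p>y}F_p\Big(\frac12+\frac\sigma\LL\Big).
\]
We use this only in the random model, where the product converges in every $L^r$ with $r<\infty$.

\begin{lem}\label{Large}
Let $\sigma>0$ be fixed.
\begin{itemize}
\item[1.] We have $\|F(\sigma)\|_2^2=(1+o(1))V/(2\sigma)$. For a fixed Riemann integrable $\varphi$ of compact support, $\sum^\sharp\varphi(u_n)/n=V(\int_0^\infty\varphi+o(1))$.
\item[2.] Let $\psi$ be fixed, real, continuous and of compact support, and let $\mu=\int_0^\infty(2e^{-\sigma v}-\frac12)\psi(v)dv$. Then
\[
\|F(\sigma)(\Pi^\sharp(\psi)-\mu)\|_2^2=\frac V{2\sigma}\Big(\int_0^\infty v\psi(v)^2dv+o(1)\Big).
\]
\item[3.] Suppose that $x\ge1$ and $|\kappa(u,v)|\le e^{-\sigma u-xv}$. Then $\|B^\sharp(\kappa)\|_2\ll_\sigma V^{1/2}/x$. For fixed $x$ we have, uniformly in $\kappa$,
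\[
\|B^\sharp(\kappa)\|_2\le\Big(\frac V{2\sigma}\Big)^{1/2}\big(C(\sigma,x)+o(1)\big),
\]
where $C(\sigma,x)=\big(\frac4{(\sigma+x)^2}+\frac1{4x^2}\big)^{1/2}+\frac3{2x}$.
\end{itemize}
\end{lem}

\begin{proof}
For fixed $z>0$, Mertens' theorem gives
\[
{\sum_n}^\sharp\,\frac{e^{-zu_n}}n=\zeta\Big(1+\frac z\LL\Big)\prod_{p\le y}\big(1-p^{-1-z/\LL}\big)=(1+o(1))\frac Vz .
\]
Part 1 follows from this and the continuity theorem for Laplace transforms.

Consider the probability measure with density $F(\sigma)^2/\|F(\sigma)\|_2^2$. Under it the angles remain independent, and for $p>y$ the density of $\theta_p$ is multiplied by $1+2b(p)e^{-\sigma u_p}/\sqrt p+O(1/p)$. So $b(p)$ has mean $2e^{-\sigma u_p}/\sqrt p+O(1/p)$ and variance $1+O(p^{-1/2})$, while $c(p^2)$ has mean $-1+O(p^{-1/2})$. Up to $o(1)$, the mean and the variance of $\Pi^\sharp(\psi)$ are therefore
\[
\sum_{p>y}\frac{u_p}p\big(2e^{-\sigma u_p}\psi(u_p)-\psi(2u_p)\big)\qquad\text{and}\qquad\sum_{p>y}\frac{u_p^2\psi(u_p)^2}p .
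\]
Mertens' theorem now gives part 2.

For part 3, consider first the terms with $q$ prime, and expand their sum in the basis $b(n)$. The coefficients in \eqref{Hecke} are non-negative, so the norm does not decrease when $\kappa$ is replaced by $e^{-\sigma u-xv}$. It is thus at most
\[
\Big\|F(\sigma)\sum_{p>y}\frac{b(p)u_pe^{-xu_p}}{\sqrt p}\Big\|_2 .
\]
Under the measure above, this sum over primes has mean $2/(\sigma+x)+o(1)$ and variance $1/(4x^2)+o(1)$. Uniformly in $x$, these two quantities are $O(1/x)$ and $O(1/x^2)$. By the triangle inequality, the higher prime powers contribute at most
\[
3\|F(\sigma)\|_2\sum_{p>y}u_p\sum_{j\ge2}p^{-j/2}e^{-jxu_p}.
\]
The double sum is $1/(2x)+o(1)$ for fixed $x$, and is $O(1/x)$ uniformly.
\end{proof}

\subsection{Proofs of Propositions \ref{Isometry} and \ref{LogDer}}
Let $\mathcal C$ be the set of $C^{r_0}$ functions on $[0,\infty)$ that are supported in $[0,1]$ and whose derivatives of orders $0,\dots,r_0$ are bounded by $1$.

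\begin{lem}\label{Split}
Let $\varphi\in\mathcal C$, and let $T$ depend only on the $\theta_p$ with $p\le y$. Then
\begin{equation}\label{SplitS}
\|MS(\varphi)-G(0)S^\sharp(\varphi)\|_2\ll\tau N,\qquad\|TMS(\varphi)\|_2\ll N\|T\|_4 .
\end{equation}
Let $x\ge1$, and let $\kappa$ be supported in $[0,1]^2$ with $e^{xv}\kappa(\cdot,v)\in\mathcal C$ for every $v$. Then
\begin{equation}\label{SplitB}
\|MB(\kappa)-G(0)B^\sharp(\kappa)\|_2\ll N\min(\tau,1/x).
\end{equation}
\end{lem}

\begin{proof}
After extending $\varphi$ to $\mathbb R$ by a fixed bounded extension operator, we may write $\varphi(u)=\int\widehat\varphi(\xi)e^{-i\xi u}d\xi$ with $\widehat\varphi(\xi)\ll(1+|\xi|)^{-r_0}$. Factoring out the $y$-smooth part of each integer gives
\begin{equation}\label{Fourier}
MS(\varphi)={\sum_{n\le K}}^{\!\sharp}\ \frac{b(n)}{\sqrt n}\int\widehat\varphi(\xi)G(\xi)e^{-i\xi u_n}d\xi .
\end{equation}
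The $b(n)$ in this sum are orthonormal and independent of $G$ and $T$, and $\sum^\sharp_{n\le K}1/n\ll V$. Both bounds in \eqref{SplitS} now follow from Lemma \ref{Small} and the inequalities of Minkowski and H\"older.

We treat $\kappa$ in the same way in its first variable, so that $\widehat\kappa(\xi,v)\ll e^{-xv}(1+|\xi|)^{-r_0}$. The powers of the primes $p\le y$ contribute
\[
{\sum_{n\le K}}^{\!\sharp}\ \frac{b(n)}{\sqrt n}\int G(\xi)\,\Pi^\flat(\widehat\kappa(\xi,\cdot))\,e^{-i\xi u_n}d\xi
\]
to $MB(\kappa)$. By \eqref{SmallPi} this has norm $\ll N\min(\tau,1/x)$. The remaining $q$ contribute $G(0)B^\sharp(\kappa)+B^\sharp(\kappa_1)$, where $\kappa_1$ depends only on the small primes, vanishes for $u>1$, and satisfies
\[
\kappa_1(u,v)\ll e^{-u-xv}\int|G(\xi)-G(0)|(1+|\xi|)^{-r_0}d\xi .
\]
Conditioning on the small primes and using part 3 of Lemma \ref{Large}, we find that $\|B^\sharp(\kappa_1)\|_2\ll\tau N/x$.
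\end{proof}

\begin{proof}[Proof of Proposition \ref{Isometry}]
The polynomial $\cS(\varphi)$ has length $K^{1-1/J+\ell_J}\le K^{1-1/(2J)}$, so by Lemma \ref{Orth} we may compute in the model. By \eqref{SplitS} and independence,
\[
\|\cS(\varphi)\|_2=\Big(\frac1V{\sum_n}^\sharp\,\frac{(\chi\varphi)(u_n)^2}n\Big)^{1/2}+O\big(\tau J^{r_0}\|\varphi\|_{C^{r_0}}\big).
\]
For every fixed $\varepsilon>0$ and large $J$ we have $\one_{[0,1-\varepsilon]}\le\chi\le\one_{[0,1]}$ on $[0,\infty)$. So part 1 of Lemma \ref{Large} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{LogDer}]
All the polynomials whose norms we need have length at most $K^{0.99}$, so we again compute in the model.

By \eqref{Convolution} we have $A'(x)+P(x)A(x)=\sqrt{28}\,MB(\kappa_x)/N$, where
\[
\kappa_x(u,v)=e^{-x(u+v)}\big(\eta(u)\eta(v)-\eta(u+v)\big).
\]
This vanishes for $u+v\le0.48$. Hence its derivatives of order at most $r_0$ are $\ll x^{r_0}e^{-0.48x}$, and $|\kappa_x(u,v)|\le e^{-0.48(x-3)}e^{-3u-3v}$. Part 1 follows from \eqref{SplitB} and part 3 of Lemma \ref{Large}, since
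\[
\sqrt{28/6}\;e^{1.44}\,C(3,3)<2.161\cdot4.221\cdot0.873<8 .
\]

Let $\psi_x(v)=e^{-xv}\eta(v)$, and note that $|\mu(x)|\le3/(2x)$. By Lemma \ref{Split},
\begin{multline*}
\|U\cdot(P(x)-\mu(x))\|_2\\=\sqrt{28/V}\,\big\|S^\sharp(e^{-14u}\eta)\,(\Pi^\sharp(\psi_x)-\mu(x))\big\|_2+O(\min(\tau,1/x)).
\end{multline*}
This is $\ll1/x$ by Lemma \ref{Large}. Now let $x$ be fixed. We have $e^{-14u}(1-\eta(u))\le e^{-6.24}e^{-u}$. So, up to $o(1)$, replacing $S^\sharp(e^{-14u}\eta)$ by $F(14)$ costs at most
\[
\sqrt{14}\,e^{-6.24}\big(C(1,x)+|\mu(x)|\big)<0.0074\cdot\frac{3.6+1.5}x<\frac{0.05}x .
\]
By part 2 of Lemma \ref{Large}, what remains is at most $1/(2x)+o(1)$. This proves part 2.

By Hoeffding's inequality $\|\sum_{J\le i<j}Z_i\|_8^2\ll j$. Thus \eqref{SplitS} gives
\[
\|U\one_{\Omega^c}\|_\HH^2\le\sum_{j>J}\frac{10^4}{j^4}\Big\|U\Big(\sum_{J\le i<j}Z_i\Big)^2\Big\|_\HH^2\ll\sum_{j>J}\frac1{j^2}=o(1).
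\]
Finally, the positivity of the coefficients in \eqref{Hecke} shows that
\[
\|S^\sharp(e^{-i\xi u}\one_{[0,1]})\|_4^4\le e^4\|F(1)\|_4^4\ll\prod_{p>y}\big(1+O(p^{-1-2/\LL})\big)\ll_J1 .
\]
Together with \eqref{Fourier} and Lemma \ref{Small}, this yields $\|U^2\|_2\ll_J1$.
\end{proof}

\section{Approximating $L(s,\sym f)$ on the real segment}

For $x\ge0$ let
\[
\cM(x)=\cS\Big(\frac{\sinh(x(1-u))}x\Big).
\]
Quotients such as this one are defined by continuity when the denominator vanishes. In this section we prove that $\cM(x)$ approximates the mollified $L$-function at all points of $[1/2,1]$ at once.

\begin{pro}\label{Approx}
There is a function $\cW\ge0$ on $\HH(K)$, with $\|\cW\|_\HH=o(1)$, such that for all $f\in\Omega$ and $0\le x\le\LL/2$,
\[
\Big|c_k(x)\,M\,L\Big(\frac12+\frac x\LL,\sym f\Big)-\cM(x)\Big|\le e^{x/4}\,\cW .
\]
Here $k$ is the weight of $f$ and $c_k(x)>0$.
\end{pro}

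We need an upper bound for the shorter mollifiers $M_j$.

\begin{lem}\label{Short}
For $j\ge J$ and $\varphi\in C_c^\infty(\mathbb R)$ we have
\[
\|M_jS(\varphi)\|_2^2\ll e^j\sum_{0\le r\le r_0}e^{-2jr}\int|\varphi^{(r)}(u)|^2du .
\]
\end{lem}

\begin{proof}
Put $\psi(u)=\int\widehat\varphi(\xi)G_j(\xi)e^{-i\xi u}d\xi$. As in \eqref{Fourier}, the left side equals $\sum\ex|\psi(u_n)|^2/n$, where $n$ runs over the integers with no prime factor $\le y_j$. The sum of $1/n$ over such $n$ with $u_n$ in a given interval of length $e^{-j}$ is $O(1)$. This follows from the upper bound sieve if $y_j\ge2$, and is trivial otherwise. Applying Sobolev's inequality on each such interval, we obtain the bound
\[
\ll\ex\int\big(e^j|\psi(u)|^2+e^{-j}|\psi'(u)|^2\big)du .
\]
Plancherel's theorem and Lemma \ref{Small} finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Approx}]
Put $\delta=x/\LL\in[0,1/2]$. The function
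\[
\Xi(w)=\gamma_k(1/2+w)L(1/2+w,\sym f)/\gamma_k(1/2)
\]
is even. Cauchy's theorem therefore gives
\[
\Xi(\delta)=\frac1{2\pi i}\int_{(2)}\frac{2w\,\Xi(w)}{w^2-\delta^2}dw=\sum_n\frac{b(n)}{\sqrt n}W\Big(\log\frac Kn\Big),
\]
where
\[
W(t)=\frac1{2\pi i}\int_{(2)}\frac{\Theta(w)e^{wt}}{w^2-\delta^2}dw,\qquad
\Theta(w)=2w\zeta(1+2w)\frac{\gamma_k(1/2+w)}{K^w\gamma_k(1/2)} .
\]
In the strip $-1\le\Re w\le5$ the function $\Theta$ is holomorphic and $\ll e^{-|\Im w|/2}$. This follows from Stirling's formula and the inequality $|\Gamma(k-\frac12+w)|\le\Gamma(k-\frac12+\Re w)$. Moreover $\Theta(\delta)$ is positive and $\asymp1$. Moving the contour to $\Re w=5$ gives $W^{(r)}(t)\ll_re^{5t}$. Moving it to $\Re w=-1$ gives
\[
W(t)=\Theta(\delta)\frac{\sinh(\delta t)}\delta+\frac{\Theta(\delta)-\Theta(-\delta)}{2\delta}e^{-\delta t}+W_1(t),\qquad W_1^{(r)}(t)\ll_re^{-t}.
\]

Let $\Delta(t)=W(t)/\Theta(\delta)-\chi(1-t/\LL)\sinh(\delta t)/\delta$. Then
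\begin{equation}\label{Difference}
\frac{M\,\Xi(\delta)}{N\LL\,\Theta(\delta)}-\cM(x)=\frac M{N\LL}\sum_n\frac{b(n)}{\sqrt n}\Delta\Big(\log\frac Kn\Big),
\end{equation}
and the first term determines $c_k(x)$. For $t\ge0$, the $r$-th derivative of $\sinh(\delta t)/\delta$ is $\ll_r(1+t)^{1-r}e^{2\delta t}$. This function occurs in $\Delta$ only for $t\le2\LL/J$, where $e^{2\delta t}\le e^{x/4}$. Hence
\begin{equation}\label{DeltaBounds}
\Delta^{(r)}(t)\ll_r\begin{cases}e^{x/4}\min(1+t,\LL/J)\,(1+t)^{-r}&\text{if }t\ge0,\\ e^{5t}&\text{if }t\le0.\end{cases}
\end{equation}

We next compare $M$ with $M_j$. On $\Omega$ we have $|X_i|\le i$ for all $i\ge J$, so \eqref{TruncExp} gives $|\mathfrak m_i|\le(1+2^{-i})e^{-X_i}$. Since $\sum_{y_j<p\le y}1/p\le j-J+O(1)$, it follows that on $\Omega$
\begin{equation}\label{Rest}
|M|\ll e^{0.6j}|M_j|\quad(j>J),\qquad\text{and}\qquad|M|\ll\LL^{0.6}.
\end{equation}
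The second bound is the case $j=\lceil\log\LL\rceil+1$ of the first, for which $M_j=1$.

Take a smooth partition of unity in $t$ consisting of functions $\omega_i$ and $\widetilde\omega_i$, $i\ge0$. Here $\omega_i$ is supported in $[e^i,e^{i+2}]$ and has $r$-th derivative $\ll_re^{-ir}$, while $\widetilde\omega_i$ is supported in $[-i,3-i]$ and has $r$-th derivative $\ll_r1$. We split \eqref{Difference} accordingly.

Consider the piece with $\omega_i$, and put $\ell=e^i/\LL$. We may suppose that $\ell\le1$, since otherwise the piece is empty. Cut $\Delta$ off smoothly to $[e^{i-1},e^{i+3}]$, without changing it on the support of $\omega_i$, and expand the result in a Fourier series of period $e^{i+3}$. By \eqref{DeltaBounds},
\[
\sum_n\frac{b(n)}{\sqrt n}(\Delta\omega_i)\Big(\log\frac Kn\Big)\ll e^{x/4}\LL\min(\ell,1/J)\sum_{\nu\in\mathbb Z}\frac{|S(\varphi_{i,\nu})|}{(1+|\nu|)^{r_0+2}},
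\]
where $\varphi_{i,\nu}(u)=\omega_i(t)\exp(2\pi\sqrt{-1}\,\nu t/e^{i+3})$ with $t=\LL(1-u)$. These functions depend on neither $x$ nor $k$.

Let $j\ge J$ be the least integer with $\ell_j\le\ell$. Then $M_jS(\varphi_{i,\nu})$ has length at most $K$. As $\ell\ge e^{-j}$, Lemmas \ref{Orth} and \ref{Short} give
\[
\|M_jS(\varphi_{i,\nu})\|_\HH\ll(e^j\ell)^{1/2}(1+|\nu|)^{r_0}.
\]
On $\Omega$, the contribution of the piece to \eqref{Difference} is thus at most $e^{x/4}\cW_i$, where $\cW_i\ge0$ does not depend on $x$ and, by \eqref{Rest},
\[
\|\cW_i\|_\HH\ll\begin{cases}\ell^{1/2}/J&\text{if }j=J,\\ N^{-1}e^{0.6j}\,\ell\,(e^j\ell)^{1/2}&\text{if }j>J.\end{cases}
\]
The pieces with $j=J$ contribute $O(1/J)$ to $\sum_i\|\cW_i\|_\HH$. If $j>J$ then $\ell_j\le\ell<e\ell_j$, so each $j$ arises from $O(1)$ values of $i$. These pieces contribute $\ll N^{-1}\sum_jj^{3/2}e^{-0.4j}\ll1/N$.

For the piece with $\widetilde\omega_i$ we use the same Fourier argument, with period $5$, and the second bound in \eqref{Rest}. Here $\Delta$ and its derivatives are $\ll e^{x/4}e^{-5i}$. The polynomials that arise have length $Ke^i$ and bounded norm in the model, so their norm over $\HH(K)$ is $\ll e^{5i/2}$ by Lemma \ref{Orth}. On $\Omega$ this piece is therefore at most $e^{x/4}\widetilde\cW_i$, with $\|\widetilde\cW_i\|_\HH\ll\LL^{-0.4}e^{-5i/2}$. The proposition follows with $\cW=\sum_i(\cW_i+\widetilde\cW_i)$.
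\end{proof}

\section{Excluding real zeros: Proof of Theorem \ref{Main}}

In this section all norms are taken over $\HH(K)$, and we omit the subscript. For $m\ge1$ let
\[
\rho_m=\sqrt{2m+1}\;\cS\big((1-u)^m\big).
\]
By Proposition \ref{Isometry} and polarization, for fixed $m$ and $n$,
\begin{equation}\label{Gram}
\ex_\HH\,\rho_m\rho_n=\frac{\sqrt{(2m+1)(2n+1)}}{m+n+1}+o(1).
\end{equation}
In particular $\|\rho_m\|=1+o(1)$ and $\ex_\HH\,\rho_1\rho_{13}=3/5+o(1)$.

\subsection{The vicinity of the central point}

\begin{lem}\label{Signs}
There is a function $\beta\ge0$ on $\HH(K)$ with $\|\beta\|^2\le1/5+o(1)$ and the following property. If $\rho_1\rho_{13}>\beta^2$, then $\rho_1,\rho_3,\dots,\rho_{13}$ are non-zero and have the same sign.
\end{lem}

\begin{proof}
Put
\[
t_m=\frac{m-4}{m+5},\qquad\varphi_m(u)=\frac{m+5}{\sqrt{12}}(1-u)^m,\qquad g_m=\cS(\varphi_m).
\]
Then $g_m$ is a positive multiple of $\rho_m$, with $g_1=\rho_1$ and $g_{13}=\rho_{13}$. Also $t_1=-1/2$ and $t_{13}=1/2$. Let $g^\pm=(g_{13}\pm g_1)/2$. For $3\le m\le11$ define $\beta_m$ by
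\[
g_m=g^++2t_m\,g^--(1-4t_m^2)\beta_m,
\]
and let $\beta=\max_{3\le m\le 11}|\beta_m|$. If $\rho_1\rho_{13}>\beta^2$, then $(g^+)^2>(g^-)^2+\beta^2$. Since $4t_m^2+(1-4t_m^2)^2\le1$, the Cauchy--Schwarz inequality shows that $g_1,g_3,\dots,g_{13}$ all have the sign of $g^+$.

It remains to bound $\|\beta\|$. A direct computation gives
\[
\int_0^1\varphi_m(u)\varphi_n(u)\,du=\frac34\cdot\frac1{1-t_mt_n}.
\]
So $\varphi_m\mapsto\frac{\sqrt3}2(1-t_mz)^{-1}$ extends to a linear isometry from the span of the $\varphi_m$ into the Hardy space $H^2$ of the unit disc. It sends the test function of $\beta_m$ to
\[
\frac{\sqrt3}8\,\frac{z^2}{1-z^2/4}\cdot\frac1{1-t_mz}.
\]
The first factor has $H^2$ norm $1/\sqrt{20}$. The second equals $1$ for $m=4$. On the unit circle it changes by at most $1/7$ from $m=4$ to $m=3$. For $m\ge4$ it changes by at most $(1-t_{m+1})^{-1}-(1-t_m)^{-1}=1/9$ from $m$ to $m+1$. By Proposition \ref{Isometry},
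\[
\|\beta\|\le\|\beta_4\|+\sum_{m=3}^{10}\|\beta_{m+1}-\beta_m\|\le\frac{1+1/7+7/9}{\sqrt{20}}+o(1)\le\frac1{\sqrt5}+o(1).\qedhere
\]
\end{proof}

To control the later coefficients we use
\[
D_1=\sum_{m\ge15\text{ odd}}\frac{14^{m-13}\,13!}{m!}\,|\rho_m-\rho_{m-2}| .
\]

\begin{lem}\label{Near}
We have $\|D_1\|\le0.15+o(1)$. If $\rho_1\rho_{13}>\beta^2$ and $|\rho_{13}|>D_1$, then
\[
\operatorname{sgn}(\rho_{13})\,\cM(x)\ge|\rho_1|/\sqrt3\qquad(0\le x\le14).
\]
\end{lem}

\begin{proof}
It follows from \eqref{Gram} that, for fixed $m\ge15$,
\[
\|\rho_m-\rho_{m-2}\|^2\le\frac4{(2m+1)(2m-3)}+o(1)\le\frac1{(m-1)^2}+o(1).
\]
Also $\|\rho_m\|\ll m^{r_0+1}$ uniformly. By dominated convergence, $\|D_1\|$ is at most $o(1)$ plus
\[
\sum_{m\ge15\text{ odd}}\frac{14^{m-13}\,13!}{m!\,(m-1)}.
\]
The first six terms are less than $0.0667$, $0.0421$, $0.0215$, $0.0090$, $0.0032$ and $0.0010$. Each later term is less than a third of the preceding one. So the sum is less than $0.15$.

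We have $\cM(x)=\sum_{m\text{ odd}}w_m\rho_m$, where $w_m=x^{m-1}/(m!\sqrt{2m+1})$. The first term is $\rho_1/\sqrt3$, and by Lemma \ref{Signs} the $\rho_m$ with $m\le11$ have the sign of $\rho_{13}$. Let $0<x\le14$, and let $W_m$ be the sum of the $w_n$ over odd $n\ge m$. For $m,n\ge13$ we have $w_{n+m-13}/w_n\le14^{m-13}13!/m!$, so $W_m/W_{13}$ obeys the same bound. Summation by parts gives
\[
\Big|\frac1{W_{13}}\sum_{m\ge13\text{ odd}}w_m\rho_m-\rho_{13}\Big|=\Big|\sum_{m\ge15\text{ odd}}\frac{W_m}{W_{13}}(\rho_m-\rho_{m-2})\Big|\le D_1 .
\]
Hence the sum of the terms with $m\ge13$ also has the sign of $\rho_{13}$.
\end{proof}

\subsection{Away from the central point}
For $x\ge14$ let $E(x)=A'(x)+P(x)A(x)$ and
\[
R(x)=\sqrt{28}\,\cS\big(e^{-xu}(1-\eta(u))-e^{-x(2-u)}\big),
\]
so that
\begin{equation}\label{AplusR}
2\sqrt{28}\,xe^{-x}\cM(x)=A(x)+R(x).
\end{equation}
We set
\begin{gather*}
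I=\int_{14}^\infty(P(x)-\mu(x))^2dx,\qquad D_2=|\rho_{13}-U|,\\
D_3=2\int_{14}^\infty\big(|E(x)|+|R'(x)|\big)e^{0.24(x-14)}dx .
\end{gather*}

\begin{lem}\label{Far}
If $I\le1/2$ and $|U|>D_3$, then
\[
\operatorname{sgn}(U)\,\cM(x)\ge e^{x/4}(|U|-D_3)\qquad(x\ge14).
\]
\end{lem}

\begin{proof}
Let $Y(x)=\int_{14}^xP(t)dt$. For $x\ge14$ we have
\[
\mu(x)\le\frac2{x+14}-\frac{1-e^{-0.48x}}{2x}<0.04 .
\]
The inequality $|t|\le0.2+1.25t^2$ gives $Y(x)\le0.24(x-14)+1.25I$, and so $e^{Y(x)}\le2e^{0.24(x-14)}$. Since $(Ae^Y)'=Ee^Y$,
\[
(A(x)+R(x))e^{Y(x)}=U+\int_{14}^xE(t)e^{Y(t)}dt+R(x)e^{Y(x)}.
\]
As $R$ tends to zero at infinity, $|R(x)|\le\int_x^\infty|R'(t)|dt$. The last two terms above therefore have total modulus at most $D_3$. By \eqref{AplusR},
\[
\operatorname{sgn}(U)\,\cM(x)\ge\frac{e^{0.76x}}{4\sqrt{28}\,x}(|U|-D_3),
\]
and the fraction exceeds $e^{x/4}$ for $x\ge14$.
\end{proof}

\begin{lem}\label{Sizes}
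We have
\[
\|D_2\|\le0.03+o(1),\qquad\|D_3\|\le0.1+o(1),\qquad\|U\one_{I>1/2}\|\le0.21+o(1).
\]
\end{lem}

\begin{proof}
Under the probability density $27(1-u)^{26}$ on $[0,1]$, the functions $u$ and $-\log(1-u)$ have means $1/28$ and $1/27$. Jensen's inequality gives
\[
\sqrt{27\cdot28}\int_0^1(1-u)^{13}e^{-14u}du\ge\sqrt{\frac{28}{27}}\exp\Big(-\frac{14}{28}+\frac{13}{27}\Big)>0.9996 .
\]
So the distance between $\sqrt{27}(1-u)^{13}$ and $\sqrt{28}e^{-14u}$ in $L^2[0,1]$ is less than $0.0283$. Inserting $\eta$ moves the second function by at most $e^{-6.72}<0.0013$. The first bound follows from Proposition \ref{Isometry}.

The same proposition shows that $\|R'(x)\|\ll x^{r_0}e^{-0.48x}$ uniformly, and that for fixed $x\ge14$
\[
\|R'(x)\|\le\sqrt{\frac{28}{2x}}\,\big(e^{-0.48x}+2e^{-x}\big)+o(1)\le1.1e^{-0.48x}+o(1).
\]
By part 1 of Proposition \ref{LogDer}, Minkowski's inequality and dominated convergence,
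\[
\|D_3\|\le\frac{2\cdot9.1\,e^{-6.72}}{0.24}+o(1)\le0.1+o(1).
\]
Similarly, part 2 of Proposition \ref{LogDer} gives
\[
\|U\one_{I>1/2}\|^2\le2\,\ex_\HH(U^2I)\le2\int_{14}^\infty\frac{0.55^2}{x^2}dx+o(1)\le0.21^2+o(1).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{Main}}
Let $\Phi=\rho_1\rho_{13}-\beta^2$, and let $\cG$ be the set of $f\in\HH(K)$ which satisfy the following conditions:
\begin{itemize}
\item[1.] $\Phi>0$;
\item[2.] $f\in\Omega$ and $I\le1/2$;
\item[3.] $|\rho_{13}|>D_1$;
\item[4.] $|\rho_{13}|>2D_2+D_3+\cW$;
\item[5.] $|\rho_1|>60\,\cW$.
\end{itemize}

Let $f\in\cG$. By condition 4, $U$ has the sign of $\rho_{13}$, and
\begin{equation}\label{UBig}
|U|-D_3>\cW,\qquad|\rho_{13}|\le2|U| .
\end{equation}
Since $60/\sqrt3>e^{14/4}$, Lemmas \ref{Near} and \ref{Far} show that $|\cM(x)|>e^{x/4}\cW$ for all $x\ge0$. By Proposition \ref{Approx}, $L(s,\sym f)$ does not vanish on $[1/2,1]$. It is positive for $s>1$ by its Euler product, and hence positive on $[1/2,1]$. By the functional equation it is positive on $[0,1]$.

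It remains to show that $\cG$ is large. By \eqref{Gram} and Lemma \ref{Signs} we have $\ex_\HH\Phi\ge2/5+o(1)$. Let $\mathcal B$ be the set on which one of conditions 2, 3 and 4 fails. Part 3 of Proposition \ref{LogDer} and Lemmas \ref{Near} and \ref{Sizes} give
\begin{align*}
\|\rho_{13}\one_{\mathcal B}\|^2&\le\big(\|U\one_{I>1/2}\|+\|U\one_{\Omega^c}\|+\|D_2\|\big)^2+\|D_1\|^2+\|2D_2+D_3+\cW\|^2\\
&\le0.24^2+0.15^2+0.16^2+o(1)\le\frac19+o(1).
\end{align*}
As $\Phi\le|\rho_1\rho_{13}|$ everywhere, we deduce that
\[
\ex_\HH(\Phi\one_\cG)\ge\ex_\HH\Phi-\|\rho_1\|\,\|\rho_{13}\one_{\mathcal B}\|-60\,\|\cW\|\,\|\rho_{13}\|\ge\frac25-\frac13+o(1).
\]
We now fix $J$ so that the right side exceeds $1/20$ for all large $K$. By \eqref{UBig}, H\"older's inequality and part 3 of Proposition \ref{LogDer},
\[
\frac1{20}\le2\,\ex_\HH\big(|\rho_1U|\one_\cG\big)\le2\|\rho_1\|\,(\ex_\HH U^4)^{1/4}\,\mathbb P_\HH(\cG)^{1/4}\ll\mathbb P_\HH(\cG)^{1/4}.
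\]
Thus $\mathbb P_\HH(\cG)\gg1$, and so $\sum_{f\in\cG}\omega_f\gg K$.

Finally we remove the harmonic weights. Lau and Wu \cite[Section 6]{LW} proved that, for fixed $z$, the sum $\sum_{f\in H_k}\omega_fL(1,\sym f)^z$ has a finite limit as $k\to\infty$. The case $z=-1$ gives $\sum_{f\in H_k}\omega_f^2\ll1/k$. By the Cauchy--Schwarz inequality,
\[
K^2\ll\Big(\sum_{f\in\cG}\omega_f\Big)^2\le|\cG|\sum_{f\in\HH(K)}\omega_f^2\ll|\cG| .
\]
Since $|\HH(K)|\asymp K^2$, the theorem is proved. \qed

\end{document}
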